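\documentclass[a4paper,10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{Rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\de}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sa}{\mathsf a}
\newcommand{\sbb}{\mathsf b}
\newcommand{\se}{\mathsf e}
\newcommand{\sff}{\mathsf f}
\newcommand{\sh}{\mathsf h}

\begin{document}

\title{Blow-up and Loss of Uniqueness for the Stable 2D Boussinesq Equations\\ with Smooth Data}
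\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that smooth initial data do not determine the evolution of an ideal stratified fluid in two dimensions. For the unforced Boussinesq equations on the torus, written around the stable profile $-x_2$, we construct a $C^\infty$ datum whose solution blows up at a finite time $T$ and has infinitely many continuous weak continuations past $T$. The continuations satisfy the energy inequality and the density variance inequality separately. The two dissipations can be prescribed independently, within a range which opens immediately after $T$.

The singularity comes from a cascade of density layers in which each layer turns its successor to the horizontal and stops its shear, with no external force. After time $T$ the cascade is traversed in the opposite direction. Mixing inside one layer releases enough potential energy and variance to start mixing inside the next larger one, so that turbulence spreads from zero length scale in an arbitrarily short time.
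\end{abstract}

\tableofcontents

\section{Introduction}

Consider an incompressible fluid with velocity $u=(u_1,u_2)$ and density $\rho=-x_2+\varrho$, where $u$ and $\varrho$ are defined on $\T^2=(\R/2\pi\mathbb Z)^2$. The \emph{stable} Boussinesq system is
\begin{equation}\label{B}
\begin{cases}
\de_t u+u\cdot\nabla u+\nabla q=-\varrho\, e_2,\\
\de_t\varrho+u\cdot\nabla\varrho=u_2,\\
\dv u=0.
\end{cases}
\end{equation}
The second equation says that $\rho$ is transported. We write $U=(u_1,u_2,\varrho)$, and $U_{\rm in}=(u_{\rm in},\varrho_{\rm in})$ for the datum. A \emph{weak solution} is a distributional solution which is weakly continuous in time with values in $L^2$. Its losses of mechanical energy and of density variance are
\begin{equation}\label{defects}
\begin{aligned}
d_1(t)&=\tfrac12\|u_{\rm in}\|_{L^2}^2-\tfrac12\|u(t)\|_{L^2}^2-\int_0^t\!\!\int_{\T^2}\varrho u_2,\\
d_2(t)&=\tfrac12\|\varrho_{\rm in}\|_{L^2}^2-\tfrac12\|\varrho(t)\|_{L^2}^2+\int_0^t\!\!\int_{\T^2}\varrho u_2 .
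\end{aligned}
\end{equation}
Both vanish for classical solutions. If viscosity and diffusion are added to \eqref{B}, they become the viscous and the diffusive dissipation. We therefore call a weak solution \emph{admissible} if $d_1\ge0$ and $d_2\ge0$ at all times. This is stronger than the single inequality $\|U(t)\|_{L^2}\le\|U_{\rm in}\|_{L^2}$, which says that $d_1+d_2\ge0$.

An admissible solution with smooth datum agrees with the classical solution for as long as the latter exists. The question studied here is whether the datum still determines the solution afterwards.

\subsection{Motivation and earlier work}

\noindent\textbf{Loss of regularity.}
Bianchini and Mart\'inez-Zoroa \cite{BM} found small data in $H^2(\R^2)$ whose solution of \eqref{B} leaves $H^2$ instantly. Their solution keeps a bounded vorticity and density gradient, and it stays unique. They record as open the question of whether smooth solutions of \eqref{B} can break down.

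For the Boussinesq equations, blow-up is known for smooth data in the presence of a boundary \cite{CH}, and for $C^{1,\alpha}$ data in the plane \cite{EP}. The layer cascade of C\'ordoba and Mart\'inez-Zoroa \cite{CM} gives blow-up with a H\"older force \cite{CLM} and with a smooth force \cite{AB}. Unforced blow-up from smooth data has recently been obtained for the three-dimensional Euler equations \cite{OA,ABC} and for the porous media equation \cite{Da,Zh}; see also \cite{inh} for the inhomogeneous Euler equations.

\medskip
\noindent\textbf{Loss of uniqueness.}
De Lellis and Sz\'ekelyhidi showed that the energy inequality does not select a unique weak solution of the Euler equations \cite{DS1}, and that continuous solutions can dissipate energy \cite{DS2}. For the Boussinesq equations, convex integration gives continuous non-conservative solutions \cite{TZ,MNY}, and admissible mixing solutions issued from a Rayleigh--Taylor discontinuity \cite{GK}. These constructions do not give non-uniqueness of admissible solutions with smooth data, since weak--strong uniqueness requires a singularity to form first. For the Euler equations, it is remarked in \cite{adm} that non-uniqueness is equivalent to the existence of a subsolution with a positive energy deficit. The difficulty is to obtain such a deficit from a smooth datum.

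\medskip
\noindent\textbf{What is new here.}
We construct both the singularity and the deficit. To our knowledge, this gives the first example of non-uniqueness of admissible solutions of the unforced Boussinesq equations with smooth data.

Two tools are taken from the Euler constructions \cite{OA,ABC}; see \cite[Section 1.2]{ABC}. One is to correct errors by prescribing particle positions at both ends of a time interval. This problem is coercive when the pressure Hessian is bounded from above, as in \cite{Br}. The other is a wave profile with a one-sided slope bound, which preserves that condition. Section~\ref{sec:layer} gives a self-contained Lagrangian version of these tools. The two new ingredients are as follows.

The first is a cascade which needs no force. A density layer strongly amplifies finer waves when it is almost horizontal and its shear almost vanishes. In \cite{AB} the force brings each layer to this position, with the help of a shooting parameter. We show that the position reproduces itself: if one layer passes through it, then a suitable choice of its amplitude makes the next layer do so too, with any prescribed accuracy (Lemma~\ref{lem:next}).

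The second is an inverse cascade of mixing. Suppose that a layer has an unstable density gradient $\eps^{-4}$ during a time $\eps$. A downward turbulent density flux releases potential energy and variance, and these can sustain a larger flux. The process can grow at a rate close to $\eps^{-2}$, which is ample to pass from the energy scale of one layer to that of the next larger one. The unstable response of the mean flow could destroy this mechanism. We therefore include each flux in the two-point problem \emph{before} constructing the finer layers. The response is then absorbed by a $C^\infty$-small change of the initial datum.

\subsection{Main result}

\begin{thm}[Blow-up and non-uniqueness from smooth data]\label{thm:main}
There exist $U_{\rm in}\in C^\infty(\T^2;\R^3)$ with $\dv u_{\rm in}=0$, times $0<T<T'$, and a continuous nondecreasing function $D:[0,T']\to[0,\infty)$, vanishing exactly on $[0,T]$, with the following properties.
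\begin{enumerate}[{\rm(i)}]
\item \textbf{Blow-up:} system \eqref{B} has a solution $U\in C^\infty([0,T)\times\T^2)\cap C([0,T]\times\T^2)$ with datum $U_{\rm in}$, and
\[
\limsup_{t\uparrow T}\ \de_{x_2}\varrho(t,0)=+\infty .
\]
\item \textbf{Uniqueness up to $T$:} every admissible solution with datum $U_{\rm in}$ equals $U$ on $[0,T]$.
\item \textbf{Non-uniqueness after $T$:} for any continuous functions $d_1,d_2$ on $[0,T']$ with $0\le d_1,d_2\le D$, there are infinitely many weak solutions in $C([0,T']\times\T^2)$ with datum $U_{\rm in}$ which satisfy \eqref{defects} for every $t\in[0,T']$.
\end{enumerate}
In particular, uniqueness of admissible solutions fails on $[0,t]$ for every $t\in(T,T']$.
\end{thm}

\begin{Rmk}[\textbf{Mixing efficiency}]
The choice $d_1=d_2=0$ gives infinitely many conservative continuations. The choice $d_1=(1-\gamma)D$, $d_2=\gamma D$ gives dissipative ones for which the fraction of the total loss due to mixing is any given $\gamma\in[0,1]$. Thus the inviscid equations and the two inequalities do not determine this fraction.
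\end{Rmk}

\begin{Rmk}[\textbf{Size of the datum}]
System \eqref{B} is invariant under $U\mapsto k^{-1}U(t,kx)$ for positive integers $k$. Hence $U_{\rm in}$ can be taken arbitrarily small in $C^\alpha$, for any $\alpha<1$. It is not small in $C^1$ or $H^2$, and it contains an overturned layer.
\end{Rmk}

\begin{Rmk}[\textbf{Scope}]
The balances \eqref{defects} are integrated in space. We do not prove their local versions, and we do not claim that the continuations are limits of viscous solutions. The continuations are only shown to be continuous, whereas the uniqueness class of \cite{BM} requires $H^1$ regularity.
\end{Rmk}

\subsection{Conventions and notation}

\begin{itemize}
\item We write $a^\perp=(-a_2,a_1)$, $a\wedge b=a_1b_2-a_2b_1$, $a\otimes b=ab^T$ and $(\nabla X)_{ij}=\de_jX_i$. A dot is a time derivative, and $\PP$ is the Leray projection. For a matrix field, $H\le K$ means $\xi\cdot H\xi\le K|\xi|^2$ everywhere.
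\item The letters $c,C$ denote positive absolute constants, which may change from line to line, also when they are exponents.
\item For a function of $t\in[0,S]$ and of two or three periodic variables, $j\le2$ and $0<\sigma\le1$, we use the Gevrey norms
\[
|f|_{j,\sigma}=\sum_{\gamma}\frac{\sigma^{|\gamma|}}{(\gamma!)^2}\|\de^\gamma f\|_j,\qquad \|f\|_j=\|f\|_{C^j([0,S];H^3)} .
\]
A \emph{Gevrey function} is one for which this norm is finite for some $\sigma$. Gevrey cutoffs exist.
\end{itemize}
Since $H^3$ is an algebra, the Leibniz rule gives, for $\sigma'<\sigma$,
\begin{gather}
|fg|_{j,\sigma}\le C|f|_{j,\sigma}|g|_{j,\sigma},\qquad
|\nabla f|_{j,\sigma'}\le \frac{C\sigma}{(\sigma-\sigma')^2}|f|_{j,\sigma},\label{G1}\\
\sum_\gamma\frac{(\sigma')^{|\gamma|}}{(\gamma!)^2}\|[\de^\gamma,g]f\|_j\le C\frac{\sigma'}{\sigma}|g|_{j,\sigma}|f|_{j,\sigma'}.\label{G2}
\end{gather}
Inequality \eqref{G2} also holds with the sums truncated to $|\gamma|\le n$. Like the product, any bounded translation-invariant bilinear map on $H^3$ is bounded in these norms.

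\section{Constructing a layer at the origin}\label{sec:layer}

\subsection{Lagrangian formulation and a two-point problem}

We allow a source in the density equation. It will vanish until the blow-up time, and afterwards it will be the divergence of the turbulent flux of a subsolution. The solutions in Theorem~\ref{thm:main} have no source.

Given a map $X(t,a)$ and a scalar $r(t,a)$, with $X-a$ and $r$ periodic, set
\begin{equation}\label{FH}
F=\nabla X,\quad \mathcal A=\ddot X+(X_2-a_2+r)e_2,\quad \mathcal N(X,r)=F^T\mathcal A,\quad
H=\big(e_2\otimes(e_2-\nabla r)-\ddot F\big)F^{-1}.
\end{equation}

\begin{Def}
Let $X$ and $r$ be smooth and odd in $a$, and of class $C^2$ and $C^1$ in $t\in[0,S]$ respectively, with $r=0$ near $a=0$. We call $(X,r)$ a \emph{flow} if $\det F=1$ and $\mathcal N(X,r)$ is the gradient of a periodic function. It has \emph{size at most $P$} if $|F|_{2,1/P}+|\nabla r|_{0,1/P}\le P$.
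\end{Def}

For a flow, $X(t,\cdot)$ is a covering of $\T^2$ of degree one, hence an area-preserving diffeomorphism. Its Eulerian field $U=(u,\varrho)$ is defined by
\[
u\circ X=\dot X,\qquad \varrho\circ X=X_2-a_2+r,\qquad\text{so that}\qquad \rho\circ X=-a_2+r .
\]
This field is odd, and it solves \eqref{B} with the source $\dot r\circ X^{-1}$ added to the density equation. Moreover $\mathcal A=-(\nabla q)\circ X$. By \eqref{FH} we always have $\nabla\mathcal A=(e_2\otimes e_2-H)F$. Thus for a flow $H=(\nabla^2q)\circ X+e_2\otimes e_2$ is symmetric: it is the Hessian of the full pressure.

For any pair $(X,r)$ with $F$ invertible and any periodic $\zeta$,
\begin{equation}\label{expand}
\begin{aligned}
\mathcal N(X+\zeta,r)&=\mathcal N(X,r)+F^T(\ddot\zeta+H^T\zeta)+\nabla\zeta^T\ddot\zeta+\nabla\big(\zeta\cdot\mathcal A+\tfrac12\zeta_2^2\big),\\
\det(F+\nabla\zeta)&=\det F+\dv\big((\det F)F^{-1}\zeta\big)+\det\nabla\zeta .
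\end{aligned}
\end{equation}
The first identity follows from $\nabla\zeta^T\mathcal A=\nabla(\zeta\cdot\mathcal A)-\nabla\mathcal A^T\zeta$, and the second from Piola's identity. The linear parts of \eqref{expand} can be inverted with no exponential loss.

\begin{lem}\label{lem:bvp}
Let $\frac1{20}\le S\le1$ and $P\ge2$. Let $E,H$ be matrix fields with $H\le4$ and $|E|_{2,1/P}+|E^{-1}|_{2,1/P}+|H|_{0,1/P}\le P$. Then the problem
\begin{equation}\label{bvp}
\ddot\zeta+H\zeta+E^T\nabla\pi=\sff,\qquad \dv(E\zeta-\sh)=0,\qquad E\zeta=\sh\ \text{ at }t=0,S
\end{equation}
has a unique solution $(\zeta,\nabla\pi)$, and
\[
|\zeta|_{2,\sigma}+|\nabla\pi|_{0,\sigma}\le P^C\big(|\sff|_{0,\sigma}+|\sh|_{2,\sigma}\big)\qquad\text{for all }\sigma\le P^{-C}.
\]
\end{lem}

\begin{proof}
We first work in $L^2$. Subtracting $E^{-1}\sh$ reduces the problem to $\sh=0$. On the Hilbert space of $\zeta\in H^1_0(0,S;L^2)$ with $\dv(E\zeta)=0$, Poincar\'e's inequality in time gives
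\[
\int_0^S\!\!\int\big(|\dot\zeta|^2-\zeta\cdot H\zeta\big)\ge\frac12\int_0^S\!\!\int|\dot\zeta|^2 .
\]
The Lax--Milgram theorem gives a unique $\zeta$ in this space such that
\[
\de_t\,\PP E^{-T}\dot\zeta=\PP\big((\de_tE^{-T})\dot\zeta+E^{-T}(\sff-H\zeta)\big).
\]
With $w=E\zeta$ we have $\PP E^{-T}\dot\zeta=\Lambda\dot w+\PP E^{-T}(\de_tE^{-1})w$. Here $\Lambda=\PP E^{-T}E^{-1}$ is $C^2$ in time, and $\Lambda\ge P^{-C}$ on divergence-free fields. It follows that $w\in H^2_tL^2$, and then that $w\in C^2_tL^2$. The field $\nabla\pi=E^{-T}(\sff-\ddot\zeta-H\zeta)$ is a gradient, and
\[
\|\zeta\|_{C^2_tL^2}+\|\nabla\pi\|_{C_tL^2}\le P^C\big(\|\sff\|_{C_tL^2}+\|\sh\|_{C^2_tL^2}\big).
\]
Difference quotients show that the solution is smooth in $a$. The pair $(\de^\gamma\zeta,\de^\gamma\nabla\pi)$ solves \eqref{bvp} with data
\[
\de^\gamma\sff-[\de^\gamma,H]\zeta-[\de^\gamma,E^T]\nabla\pi\qquad\text{and}\qquad \de^\gamma\sh-[\de^\gamma,E]\zeta .
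\]
Three steps of induction give the same bound with $H^3$ in place of $L^2$. Apply this bound to each $\de^\gamma\zeta$ and sum over $|\gamma|\le n$. By \eqref{G2} the commutators are absorbed when $\sigma\le P^{-C}$. Finally let $n\to\infty$.
\end{proof}

\subsection{Adding one layer}

Fix a flow and a vector $v=(v_1,-1)$. Set
\[
E=F^{-1},\qquad m=-v^\perp=(-1,-v_1),\qquad \tau=Fv,\qquad g=-Fe_1,\qquad \nu=E^Tm=-\tau^\perp .
\]
Then $\nu\cdot\tau=0$ and $\nu\cdot g=g\wedge\tau=1$. A wave with phase $m\cdot a$ displaces particles along its crests, whose direction is $\tau$. Its amplitude is governed by
\[
\mathcal L_aw=\tau\cdot(\de_t^2+H)(w\tau).
\]
At $a=0$, \eqref{FH} gives $\ddot\tau+H\tau=-e_2$. Thus $\mathcal L_0y=0$ is the equation
\begin{equation}\label{ode}
\de_t\big(|\tau|^2\dot y\big)=\tau_2\,y,\qquad \tau=F(t,0)v .
\end{equation}
For a solution of \eqref{ode}, the remaining component of $(\de_t^2+H)(y\tau)$ at $a=0$ is
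\begin{equation}\label{Theta}
\Theta:=\nu\cdot(\de_t^2+H)(y\tau)=y\,\tau_1-2\dot y\;\tau\wedge\dot\tau .
\end{equation}
We say that $y$ is \emph{$P$-increasing} if $0<y\le P$, $|\dot y|\le Py$, and $y(t')\le Py(t)$ whenever $t'\le t$.

\begin{prop}\label{prop:layer}
There is a constant $C_0$ such that the following holds for $P\ge C_0$ and $\lambda\ge P^{C_0}$. Let $(X,r)$ be a flow of size at most $P$ on $[0,S]$, where $\frac1{20}\le S\le\frac12$, with $H\le K\le3$. Let $|v|\le P$, and let $y$ be a $P$-increasing solution of \eqref{ode} with $\Theta\ge-1/P$. Let $r'$ be odd, $C^1$ in time and zero near $a=0$, with $\delta:=|r'|_{0,\lambda^{-3}}\le\lambda^{-C_0}$. Then there is a flow $(X_+,r+r')$ on $[0,S]$, of size at most $\lambda^{C_0}$, such that:
\begin{enumerate}[{\rm(a)}]
\item $H_+\le K+3/P$.
\item With $\hat F(t)=F(t,0)+y(t)\,\tau(t,0)\otimes m$, we have $\sum_{i\le2}|\de_t^i(F_+-\hat F)|\le1/P$ for $|a|\le\lambda^{-2}$. Also $|F_+-F|\le1/P$ at distance at least $1/P$ from the origin of $\T^2$.
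\item $\|U_+-U\|_{L^\infty}\le\lambda^{-1/2}$. For every $k\ge0$ and every $t$, the $C^k$ norms of $(X_+-X)(t)$ and $(\dot X_+-\dot X)(t)$ are at most
\[
C_k\Big[\lambda^{-1}P^{C_0(k+1)}+\lambda^{C_0(k+1)}\big(y(t)+\delta+2^{-\lambda^{1/20}}\big)\Big].
\]
\item For fixed $X,r,v,P,\lambda$, the function $F_+(\cdot,0)\in C^2$ depends continuously on $y$ and $r'$.
\end{enumerate}
\end{prop}

\begin{proof}
The constants $C$ below do not depend on $C_0$, which is chosen last.

\medskip
\noindent\textbf{Step 1: The leading wave.}
A superscript $y$ on a norm means that the function and its time derivatives are divided by $y(t)$ before the supremum in time is taken. We have
\[
y\,\mathcal L_0(y\omega)=\de_t\big(|\tau|^2y^2\dot\omega\big).
\]
Since $y$ is $P$-increasing and $|\tau|\ge P^{-C}$, two integrations show that the solution of $\mathcal L_0w=\sff$ with $w(0)=\dot w(0)=0$ satisfies
\[
\sup_t y^{-1}\big(|w|+|\dot w|+|\ddot w|\big)\le P^C\sup_t y^{-1}|\sff| .
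\]
This also holds for $L^2$-valued functions. The coefficients of $\mathcal L_a-\mathcal L_0$ are $O(P^C|a|)$. Hence the same bound holds for $\mathcal L_a$ on $|a|\le\ell$, where $\ell=P^{-C}\le1/P$ is small enough. Commuting derivatives as in Lemma~\ref{lem:bvp}, we get $|w|^y_{2,\sigma}\le P^C|\sff|^y_{0,\sigma}$ for $\sigma\le P^{-C}$, when $\sff$ is supported in $|a|\le\ell$. The functions may also depend on a phase $\theta\in\T$.

It follows that the system
\begin{equation}\label{osc}
\ddot Z+HZ+\Psi\nu=\sff,\qquad \nu\cdot Z=\sh
\end{equation}
has a linear solution operator which preserves support in $|a|\le\ell$ and zero average in $\theta$, with
\begin{equation}\label{oscest}
|Z|^y_{2,\sigma}+|\Psi|^y_{0,\sigma}\le P^C\big(|\sff|^y_{0,\sigma}+|\sh|^y_{2,\sigma}\big).
\end{equation}
Indeed, take $Z=w\tau+\sh g$ with $\mathcal L_aw=\tau\cdot(\sff-(\de_t^2+H)(\sh g))$, and $\Psi=g\cdot(\sff-\ddot Z-HZ)$.

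Let $y_a$ solve $\mathcal L_ay_a=0$ with the same Cauchy data as $y$ at $t=0$. Then $y_a-y=O(P^C\ell)$ in $C^2_t$ for $|a|\le\ell$. Write $(\de_t^2+H)(y_a\tau)=-\Psi_a\nu$. After decreasing $\ell$ by a power of $P$, \eqref{Theta} gives
\[
-P^C\le\Psi_a|\nu|^2\le-\Theta+1/P\le2/P .
\]
Let $0\le\chi(a)\le1$ be a fixed even Gevrey cutoff, rescaled to be supported in $|a|\le\ell$ and equal to $1$ on $|a|\le\ell/2$. Let $f$ be the odd trigonometric polynomial with $f'=(K_n-1)/(n-1)$, where $K_n=\sum_{|k|<n}(1-|k|/n)e^{ik\theta}$ is the Fej\'er kernel. Then $f'(0)=1$ and $-1/(n-1)\le f'\le1$. Taking $n$ of size $P^C$, we obtain
\begin{equation}\label{sign}
\chi\,f'\,\Psi_a|\nu|^2\le 2/P .
\end{equation}
The pair $(Z^0,\Psi^0)=\chi f(\theta)\,(y_a\tau,\Psi_a)$ solves \eqref{osc} with zero data. Since $\mathcal L_a(\chi(y_a-y))=-\chi\mathcal L_ay$, its weighted Gevrey norms are at most $P^C$ at some radius $\sigma_0=P^{-C}$. We take $\sigma_0$ small enough for \eqref{oscest} and Lemma~\ref{lem:bvp} to apply.

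\medskip
\noindent\textbf{Step 2: An approximate flow.}
We look for $\zeta=\lambda^{-1}Z(t,a,\lambda m\cdot a)$, with a pressure correction of the form $\lambda^{-2}\Pi(t,a,\lambda m\cdot a)+\lambda^{-1}\pi(t,a)$. A bar denotes the average in $\theta$, and a tilde the remainder. All terms depending on $\theta$ will be supported in $|a|\le\ell$, so the substitution defines functions on $\T^2$. Put
\[
\Gamma=\de_\theta Z\wedge(v\cdot\nabla Z)+\lambda^{-1}\det\nabla Z,\qquad
\Pi=\de_\theta^{-1}\big(\Psi-(\de_\theta Z\cdot\ddot Z)^{\sim}\big).
\]
Then $\det\nabla\zeta=\lambda^{-1}\Gamma$. As $\Gamma$ is a sum of Jacobians, $\bar\Gamma$ has zero integral. By \eqref{expand}, $(X+\zeta,r)$ is a flow provided that
\begin{align}
&\ddot{\tilde Z}+H\tilde Z+\Psi\nu=-\lambda^{-1}E^T\big(\nabla\Pi+(\nabla Z^T\ddot Z)^\sim\big),
&&\nu\cdot\tilde Z=-\lambda^{-1}\de_\theta^{-1}\big(\dv(E\tilde Z)+\tilde\Gamma\big),\label{sys1}\\
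&\ddot{\bar Z}+H\bar Z+E^T\nabla\pi=-\nu\,\overline{\de_\theta Z\cdot\ddot Z}-\lambda^{-1}E^T\,\overline{\nabla Z^T\ddot Z},
&&\dv\big(E\bar Z+\nabla\Delta^{-1}\bar\Gamma\big)=0.\label{sys2}
\end{align}
For $\Xi=(\tilde Z,\Psi,\bar Z)$, define $\mathcal T\Xi$ as follows. Evaluate the right-hand sides and $\Gamma$ at $\Xi$. Solve \eqref{sys1} with the operator of Step 1 and add $(Z^0,\Psi^0)$. Solve \eqref{sys2} by Lemma~\ref{lem:bvp}. We use
\[
\Xi^0=(Z^0,\Psi^0,0),\qquad |\Xi|_\sigma=|\tilde Z|^y_{2,\sigma}+|\Psi|^y_{0,\sigma}+\lambda^{-1/2}|\bar Z|_{2,\sigma},
\]
together with $J=\lceil\lambda^{1/20}\rceil$ and $\sigma_i=\sigma_0(1-i/2J)$ for $0\le i\le J$.

Every source term in \eqref{sys1} carries $\lambda^{-1}$. It also has a factor $\tilde Z$ or $\Psi$, which supplies the weight $y$ and the support condition. The only terms in \eqref{sys2} without $\lambda^{-1}$ are
\[
\overline{\de_\theta\tilde Z\cdot\ddot{\tilde Z}}\qquad\text{and}\qquad\overline{\de_\theta\tilde Z\wedge(v\cdot\nabla\tilde Z)} .
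\]
They do not involve $\bar Z$, and they vanish at $\Xi^0$ because $\overline{ff'}=0$. No term has more than two derivatives in $(a,\theta)$. Hence \eqref{G1} gives
\[
|\mathcal T\Xi^0-\Xi^0|_{\sigma_1}\le P^CJ^4\lambda^{-1},\qquad
|\mathcal T\Xi-\mathcal T\Xi'|_{\sigma_{i+1}}\le P^CJ^4\lambda^{-1/2}|\Xi-\Xi'|_{\sigma_i},
\]
whenever $\Xi$ and $\Xi'$ are within $\lambda^{-1/2}$ of $\Xi^0$ in $|\cdot|_{\sigma_i}$. For large $C_0$ we have $P^CJ^4\le\frac12\lambda^{1/4}$. By induction, the iterates $\Xi^i=\mathcal T^i\Xi^0$ satisfy
\begin{equation}\label{iter}
|\Xi^i-\Xi^{i-1}|_{\sigma_i}\le2^{-i}\lambda^{-3/4},\qquad |\Xi^i-\Xi^0|_{\sigma_i}\le\lambda^{-3/4}\qquad(1\le i\le J).
\end{equation}
Thus $\Xi^J$ solves \eqref{sys1}--\eqref{sys2} up to errors of Gevrey norm $\lambda^C2^{-J}$ at radius $\sigma_0/4$.

Let $Y=X+\zeta$, with $\zeta$ built from $\Xi^J$. Let $F_Y,H_Y$ be given by \eqref{FH} for the pair $(Y,r+r')$. The substitution $\theta=\lambda m\cdot a$ costs at most a factor $CP\lambda$ per derivative. Therefore $|F_Y|_{2,\lambda^{-4}}\le\lambda^C$, and
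\[
\mathcal N(Y,r+r')=\text{gradient}+\se_1,\qquad\det F_Y=1+\se_2,\qquad
|\se_1|_{0,\lambda^{-4}}+|\se_2|_{2,\lambda^{-4}}\le\lambda^C(2^{-J}+\delta).
\]
A Neumann series for $(1+\se_2)^{-1}$ gives $|F_Y^{-1}|_{2,\lambda^{-4}}+|H_Y|_{0,\lambda^{-4}}\le\lambda^C$. With $\psi(a)=\chi(a)f'(\lambda m\cdot a)$, \eqref{iter} gives
\begin{equation}\label{FY}
F_Y=F^\sharp+O(\lambda^{-2/3})\ \text{ in }C^2_tL^\infty,\qquad F^\sharp=F+\psi\,y_a\,\tau\otimes m .
\end{equation}
We have $\det F^\sharp=1$, $(F^\sharp)^T\nu=m$, and
\[
\ddot F^\sharp=-HF^\sharp+e_2\otimes(e_2-\nabla r)-\psi\Psi_a\,\nu\otimes m .
\]
Together with \eqref{sign}, this yields
\begin{equation}\label{HY}
H_Y=H+\psi\Psi_a\,\nu\otimes\nu+O(\lambda^{-1/2})\le K+\tfrac{5}{2P}.
\end{equation}

\medskip
\noindent\textbf{Step 3: The exact flow.}
By \eqref{expand}, $(Y+\eta,r+r')$ is a flow if $\eta$ solves \eqref{bvp} with coefficients $E_Y=F_Y^{-1}$ and $H_Y^T$, and with data
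\[
\sff=-E_Y^T\big(\se_1+\PP(\nabla\eta^T\ddot\eta)\big),\qquad
\sh=-\se_2E_Y\eta-\nabla\Delta^{-1}(\se_2+\det\nabla\eta).
\]
Here $\se_2$ has zero integral because $Y-a$ is periodic. The quadratic terms lose no derivative. Indeed, $\operatorname{curl}(\nabla\eta^T\ddot\eta)$ and $\det\nabla\eta$ are products of first derivatives, and $H^2(\T^2)$ is an algebra. The corresponding bilinear maps are thus bounded on $H^3$, and hence in the Gevrey norms.

By \eqref{HY}, Lemma~\ref{lem:bvp} applies with $\lambda^C$ in place of $P$. For large $C_0$, the contraction principle gives a solution with
\begin{equation}\label{eta}
|\eta|_{2,\lambda^{-C}}\le\lambda^C(2^{-J}+\delta)\le\lambda^{-1}.
\end{equation}
Set $X_+=Y+\eta$. All steps respect the symmetry $(a,\theta)\mapsto(-a,-\theta)$, so $X_+$ is odd.

The size bound, (a) and (b) follow from \eqref{FY}--\eqref{eta}, since $F^\sharp-\hat F=O(P^C/\lambda)$ in $C^2_t$ for $|a|\le\lambda^{-2}$. The $C^k$ bound in (c) follows from $X_+-X=\lambda^{-1}\bar Z+\lambda^{-1}\tilde Z+\eta$, by \eqref{iter} and \eqref{eta}. This displacement and its time derivative are uniformly $O(P^C/\lambda)$, and $|\nabla U|\le P^C$, which gives the bound on $U_+-U$. Finally, $\ell$, $f$, $J$ and the radii depend only on $P$ and $\lambda$. The construction consists of finitely many continuous operations and a uniform contraction, which proves (d).
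\end{proof}

\section{Growth and turning of the layers}\label{sec:ode}

For small $\eps>0$ we use the parameters
\begin{equation}\label{param}
L=\log(1/\eps),\qquad p=e^{L^{3/4}},\qquad P=\eps^{-10},\qquad\lambda=e^{L^2},\qquad b=e^{-L^3},\qquad N=\lceil\eps^{-1/4}\rceil .
\end{equation}
Thus $p=\eps^{-o(1)}$. We write $O^*(\eps^k)$ for a quantity bounded by $p^C\eps^k$. Throughout this section, $\eps$ is smaller than a suitable absolute constant.

\subsection{The inductive configuration}

The next definition describes a wave whose shear vanishes a time $\eps$ before its crests become horizontal.

\begin{Def}
A \emph{stage} with parameter $\eps$ consists of a flow $(X,r)$ on $[0,S]$, a vector $v=(v_1,-1)$, a solution $y$ of \eqref{ode}, and a time $t_*\ge\frac1{20}$ with $t_*+2\eps<S\le\frac12$, such that:
\begin{enumerate}
\item[(S1)] the flow has size at most $p$, $H\le3-\eps$, and $r=0$ for $t\le t_*+2\eps$;
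\item[(S2)] $|v|\le p$, $y$ is $p$-increasing, and $\Theta\ge-\eps^{15}$ on $[0,S]$;
\item[(S3)] at $t=t_*$ and $a=0$,
\[
y=1,\qquad\dot y=0,\qquad\alpha:=\tau_1\ge1/p,\qquad\beta:=\dot\tau_2\ge1/p,\qquad\tau_2=-\beta\eps .
\]
\end{enumerate}
\end{Def}

\begin{lem}\label{lem:first}
For every sufficiently small $\eps$ there is a stage with parameter $\eps$ and $r=0$.
\end{lem}

\begin{proof}
Take the internal wave $X=(a_1,\,a_2+\sin t\,\sin a_1)$ on $[0,\frac15]$. Then $\mathcal A=0$ and $H=e_2\otimes e_2$. For $v=(10,-1)$ we have $\tau(t,0)=(10,\,10\sin t-1)$, so $|\tau_2|\le1$ and $|\tau\wedge\dot\tau|\le|\tau|^2$. Choose $t_*$ near $\arcsin\frac1{10}$ with $1-10\sin t_*=10\eps\cos t_*$. Solve \eqref{ode} with $y(t_*)=1$ and $\dot y(t_*)=0$. Then $|\tau|^2|\dot y|\le\frac15\sup|y|$. This gives $|y-1|\le\frac1{100}$ and $\Theta\ge10y-\frac25\sup|y|>0$. The remaining conditions hold once $p$ is large.
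\end{proof}

Given a stage, write $t=t_*+\eps s$. For a parameter $\mu\in[\frac1{40},1]$, put
\begin{equation}\label{A}
A=\frac{\alpha}{\mu\beta^2\eps^4},\qquad\hat F=F(t,0)+Ay\,\tau(t,0)\otimes m,\qquad\xi(t)=\hat F(t)^{-1}e_2 .
\end{equation}
We have $\det\hat F=1$ and $\xi_2=\hat F_{11}=F_{11}-Ay\tau_1$. Hence
\begin{equation}\label{xi}
|\xi|\le\eps^{-5},\qquad \xi_2=\hat F_{11}\le-2\eps^{-3}\qquad\text{for }0\le s\le2 .
\end{equation}

We also prepare the flux which will mix this layer. Fix a smooth nondecreasing $\vartheta$, equal to $0$ for $s\le1$ and to $1$ for $s\ge\frac32$. Fix an even Gevrey function $\varphi_\circ\ge0$ with integral one, supported in $\frac12\le|a|\le1$. Set
\begin{equation}\label{heat}
B_\eps(t)=b\,\vartheta(s)^N,\qquad\varphi(a)=\lambda^4\varphi_\circ(\lambda^2a),\qquad
r'(t,a)=\int_0^t\dot B_\eps(t')\,\xi(t')\cdot\nabla\varphi(a)\,dt' .
\end{equation}
Considering separately the cases $\vartheta\ge1/e$ and $\vartheta<1/e$, we find
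\begin{equation}\label{rate}
0\le\dot B_\eps\le C\eps^{-5/4}\big(B_\eps+be^{-N}\big).
\end{equation}
Moreover $|r'|_{0,\lambda^{-3}}\le\lambda^Cb$. Proposition~\ref{prop:layer} therefore applies with amplitude $Ay$, this source $r'$, and the values of $P$ and $\lambda$ in \eqref{param}. It gives a flow $(X_+,r+r')$ on $[0,S]$, with $F_+(\cdot,0)$ depending continuously on $\mu$.

\subsection{Reproduction of the configuration}

\begin{lem}\label{lem:next}
There is $\mu\in[\frac1{40},1]$ such that the restriction of $(X_+,r+r')$ to $[0,t_*+2\eps]$ is the flow of a new stage. Its parameter $\eps_+=e^{-L_+}$, time $t_*^+$ and amplitude $y_+$ satisfy
\[
L^3\le L_+\le2L^3,\qquad t_*<t_*^+<t_*^++2\eps_+<t_*+\eps,\qquad y_+\le\exp(-\eps^{-1/20})\ \text{ on }[0,t_*].
\]
\end{lem}

\begin{proof}
All vectors are evaluated at $a=0$, and a prime denotes $d/ds$.

\medskip
\noindent\textbf{Step 1: The rescaled equation.}
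Let $\phi(s)=s^2/2-s^3/6$. By (S3) and \eqref{ode}, the following expansions hold in $C^1_s([0,2])$:
\begin{gather*}
\tau_1=\alpha+O^*(\eps),\qquad\tau_2=-\beta\eps\,\phi''+O^*(\eps^2),\\
|\tau|^2\dot y=-\beta\eps^2\phi'+O^*(\eps^3),\qquad1-y=\beta\alpha^{-2}\eps^3\phi+O^*(\eps^4).
\end{gather*}
From $g\wedge\tau=1$ we also get $g_2=-1/\alpha+O^*(\eps)$.

Choose $v_+=v+e_1/A$ and $\tau_+=F_+v_+$. By Proposition~\ref{prop:layer}(b),
\[
\tau_+=(1-y)\tau-g/A+O^*(\eps^{10}).
\]
Hence, in $C^1_s([0,2])$,
\begin{equation}\label{tauplus}
\tau_{+,1}=\frac{\beta\eps^3}{\alpha}\big(\phi+O^*(\eps)\big),\qquad
\tau_{+,2}=\frac{\beta^2\eps^4}{\alpha^2}\big(\mu-h+O^*(\eps)\big),
\end{equation}
where
\[
h=\phi\phi''=\tfrac16s^2(1-s)(3-s).
\]
Note that $h(1)=0$, $\max_{[0,1]}h<\frac12$ and $\int_0^1h=\frac1{30}$. Also $h'>0$ on $(0,s_m)$ and $h'<0$ on $(s_m,1]$, where $s_m=(3-\sqrt3)/2$.

Equation \eqref{ode} for $\tau_+$ becomes
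\begin{equation}\label{model}
(\sa^2y_+')'=\sbb\,y_+,\qquad\sa=\frac{\alpha|\tau_+|}{\beta\eps^3},\qquad\sbb=\frac{\alpha^2\tau_{+,2}}{\beta^2\eps^4}=\mu-h+O^*(\eps).
\end{equation}
Put $s_0=\eps^{1/10}$ and $s_1=\frac1{200}$. Since $\phi\ge s^2/6$ on $[0,2]$, we have $\sa=\phi+O(\eps^{1/2})$ in $C^1([s_0,2])$.

\medskip
\noindent\textbf{Step 2: Amplification.}
Let $e=\tau_+/|\tau_+|$. In terms of $z=|\tau_+|y_+$, the amplitude equation on $[0,t_*+2\eps]$ is
\[
\ddot z=Qz,\qquad -4\le Q=|\dot e|^2-e\cdot H_+e\le\lambda^C .
\]
Choose the solution with $\dot z(0)=4z(0)>0$. Comparison in the Riccati equation for $\dot z/z$ gives
\[
0<2\tan(\arctan2-2t)\le\dot z/z\le\lambda^C,
\]
because $t\le\frac12$. Thus $z$ is positive and increasing, and
\begin{equation}\label{mono}
|\dot y_+|\le\lambda^Cy_+,\qquad y_+(t')\le\lambda^Cy_+(t)\quad\text{for }t'\le t .
\end{equation}
Normalize $y_+=1$ at $s=s_1$. The function $w=\sa y_+'/y_+$ satisfies $w\ge-\sa'$, since $z$ increases, and
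\[
\sa w'=\sbb-w^2-\sa'w .
\]
On $[s_0,s_1]$ we have $0\le\sa'\le\sqrt\mu/10$ and $|\sbb-\mu|\le\mu/10$. There the right-hand side is at least $\mu/2$ if $w\le\sqrt\mu/2$, and at most $-w^2/2$ if $w\ge2\sqrt\mu$. Since $\int_{s_0}^{2s_0}ds/\sa\ge c/s_0$ is large, it follows that
\begin{equation}\label{wbound}
\tfrac12\sqrt\mu\le w\le2\sqrt\mu\qquad\text{on }[2s_0,s_1].
\end{equation}
Integrating $y_+'/y_+=w/\sa$ over $[2s_0,s_1]$ and using \eqref{mono}, we obtain
\begin{equation}\label{seed}
y_+\le\lambda^C\exp(-c\,\eps^{-1/10})\qquad\text{for }0\le t\le t_*+2s_0\eps .
\end{equation}
On $[s_1,2]$ we have $c\le\sa\le C$. So \eqref{model}, \eqref{wbound} and the monotonicity of $z$ give $c\le y_+\le C$ and $|y_+'|\le C$ there. All these bounds are uniform in $\mu$.

\medskip
\noindent\textbf{Step 3: Choice of the amplitude.}
Let $W=\sa^2y_+'$. Then $W'=\sbb y_+$ and $W(s_1)\ge c$. For $\mu=1$ we have $\sbb>0$ on $[s_1,1]$, so $\min_{[s_1,1]}W>0$. For $\mu=\frac1{40}$ we use $(W/y_+)'=\sbb-w^2\le\sbb$ and \eqref{wbound} to get
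\[
(W/y_+)(1)\le2\sa(2s_0)+\int_{2s_0}^1\sbb\,ds=\tfrac1{40}-\tfrac1{30}+o(1).
\]
Thus $\min_{[s_1,1]}W\le-c$ in this case. By continuity there is $\mu$ for which
\[
\min_{[s_1,1]}W=-b^2 .
\]
Fix this $\mu$, and let $\bar s$ be a minimum point. It is interior, since $W(s_1)>0$ and $W'(1)>0$. Hence $\sbb(\bar s)=0$, that is, $h(\bar s)=\mu+o(1)$. As $h(1)=0$, this gives $\bar s\le1-c$.

Next, $\int_{s_1}^{\bar s}\sbb y_+\le-c$. So $h$ exceeds $h(\bar s)+c$ somewhere to the left of $\bar s$, and this forces $\bar s\ge s_m+c$. Consequently $c\le\sbb'\le C$ on a neighborhood of $\bar s$ of fixed size. In this neighborhood $W+b^2$ is comparable to $(s-\bar s)^2$. Hence $W$ has a zero $s_*<\bar s$ such that $\bar s-s_*$ and $-\sbb(s_*)/\sbb'(s_*)$ are both comparable to $b$. Define
\[
t_*^+=t_*+\eps s_*,\qquad\eps_+=-\eps\,\sbb(s_*)/\sbb'(s_*),
\]
and normalize again so that $y_+(t_*^+)=1$. This changes $y_+$ by a factor in $[c,C]$. We have $L_+=L^3+L+O(1)$ and $t_*^++2\eps_+<t_*+\eps$. The stated bound for $y_+$ follows from \eqref{seed}.

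\medskip
\noindent\textbf{Step 4: The conditions of a stage.}
The number $p_+=\exp(L_+^{3/4})\ge\exp(L^{9/4})$ exceeds every fixed power of $\lambda$. Condition (S1) follows from Proposition~\ref{prop:layer}, because $r+r'=0$ for $s\le1$ and $3-\eps+3\eps^{10}\le3-\eps_+$. Condition (S3) holds by construction, as \eqref{tauplus} gives $\alpha_+,\beta_+\ge\eps^4$. By Step 2, $y_+$ is $p_+$-increasing.

It remains to bound $\Theta_+$. For $t\le t_*+2s_0\eps$, \eqref{mono} and \eqref{seed} give
\[
|\Theta_+|\le\lambda^C\exp(-c\,\eps^{-1/10})\le\eps_+^{15}.
\]
For $2s_0\le s\le2$, Step 2 and \eqref{tauplus} give
\[
\tau_{+,1}\ge p^{-C}\eps^{16/5},\qquad|\dot y_+|\le C\eps^{-6/5}y_+,\qquad\tau_+\wedge\dot\tau_+=O^*(\eps^6).
\]
Thus $\Theta_+>0$ there, by \eqref{Theta}.
\end{proof}

\section{From subsolutions to continuous solutions}\label{sec:ci}

We regard $U$ as a three-component field independent of a third space variable, so that $\nabla=(\de_1,\de_2,0)$. With $\mathcal JU=(0,-U_3,U_2)$, system \eqref{B} is the case $R=0$ of
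\begin{equation}\label{relaxed}
\de_tV+\dv(V\otimes V+R)+\nabla q=\mathcal JV,\qquad\dv V=0 .
\end{equation}
Let $\Omega=I\times\T^2$, with $I$ an open interval. A \emph{subsolution} is a continuous pair $(V,R)$ on $\Omega$, with $R$ a symmetric $3\times3$ matrix field, which solves \eqref{relaxed} in distributions. For a field $G$ with zero average, set
\[
\mathcal DG=\nabla w+\nabla w^T-(\dv w)\operatorname{Id},\qquad w=\Delta^{-1}G .
\]
Then $\mathcal DG$ is symmetric, has zero average, and satisfies $\dv\mathcal DG=G$. The operator $\mathcal D:L^4\to C^0$ is compact.

The following is a Nash iteration in the style of \cite{Na,DS2}. We include the proof because we need to preserve the spatial averages of all quadratic quantities.

\begin{lem}\label{lem:ci}
Let $(V,R)$ be a subsolution with $R>0$. Then there are infinitely many continuous weak solutions $U$ of \eqref{B} on $\Omega$ such that
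\[
|U-V|\le C\sqrt{\tr R},\qquad\int_{\T^2}U\otimes U=\int_{\T^2}(V\otimes V+R)\quad\text{for every }t\in I .
\]
\end{lem}

\begin{proof}
\textbf{Step 1: One direction.}
Let $(V,R)$ be any subsolution, $\gamma\in C_c^\infty(\Omega)$, $e\in\R^3$ a unit vector and $\eta>0$. We claim that there is a subsolution $(V',R')$ with
\begin{equation}\label{cistep}
|V'-V|\le C|\gamma|+\eta,\qquad\sup_t\|V'-V\|_{H^{-1}}\le\eta,\qquad|R'-R+\gamma^2e\otimes e|\le\eta,
\end{equation}
and $\int(V'\otimes V'+R')=\int(V\otimes V+R)$ at every time. Moreover, it equals $(V,R)$ outside the time projection of $\supp\gamma$.

Write $(e\cdot e_1,e\cdot e_2)=\varsigma k^\perp$, with $\varsigma\in\R$ and $k\in\R^2$ a unit vector. Take smooth functions $\chi_1,\dots,\chi_n$ with small supports and bounded overlap, such that $\sum\chi_i^2=1$ on $\supp\gamma$. Let $V^i=(u^i,\varrho^i)$ be a value of $V$ on $\supp\chi_i$. For large $\Lambda$ define, in local coordinates,
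\[
\theta_i=\Lambda i\;k\cdot(x-u^it),\qquad\psi_i=\frac{\sqrt2\,\gamma\chi_i\sin\theta_i}{\Lambda i},\qquad
W^i=\big(\varsigma\nabla^\perp\psi_i,\ (e\cdot e_3)\,k\cdot\nabla\psi_i\big).
\]
Each $W^i=\sqrt2\,\gamma\chi_i\,e\cos\theta_i+O(1/\Lambda)$ is divergence free and has zero average. Put $W=\sum W^i$ and
\[
\Sigma=W\otimes W-\gamma^2e\otimes e,\qquad G=\sum_i(\de_t+u^i\cdot\nabla)W^i-\mathcal JW+\dv\Sigma .
\]
The field $G$ has zero average. It is bounded uniformly in $\Lambda$, because $(\de_t+u^i\cdot\nabla)\theta_i=0$ and $k\cdot(W_1,W_2)=O(1/\Lambda)$. The frequencies $\Lambda i$ are distinct, so $W$, $\Sigma$ and $G$ tend weakly to zero as $\Lambda\to\infty$, uniformly in $t$. Hence $\mathcal DG\to0$ uniformly. Set $V'=V+W$ and
\[
R'=R-\gamma^2e\otimes e-\sum_i\big[W^i\otimes(V-V^i)+(V-V^i)\otimes W^i\big]-\mathcal DG-\langle\Sigma\rangle,
\]
where $\langle\Sigma\rangle$ is the spatial average. Then $V\otimes V+R$ changes by
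\[
\sum_i\big(W^i\otimes V^i+V^i\otimes W^i\big)+\Sigma-\langle\Sigma\rangle-\mathcal DG .
\]
This matrix has zero average and divergence $\mathcal JW-\de_tW$, so \eqref{relaxed} is preserved. We obtain \eqref{cistep} by taking the supports small and then $\Lambda$ large.

\medskip
\noindent\textbf{Step 2: Iteration.}
We use Nash's decomposition \cite{Na,Sz}. There are unit vectors $e^l$ and smooth functions $\Gamma_l$ on the cone of positive definite $3\times3$ matrices, with compact and locally finite supports, such that $Q=\sum\Gamma_l(Q)^2e^l\otimes e^l$ for all $Q>0$, with at most $C$ nonzero terms for each $Q$.

Now let $R>0$, and choose a smooth $\tilde R$ with $\frac23R\le\tilde R\le\frac56R$. Using a partition of unity in time, write $\tilde R=\sum\gamma_l^2e^l\otimes e^l$ with $\gamma_l\in C_c^\infty(\Omega)$. The sum is locally finite and has bounded overlap. Apply Step 1 to the terms one after another. Take the $l$-th error $\eta_l$ below $2^{-l}\min\{\eta,\,m_l/10,\,\sqrt{m_l}\}$, where $l\ge1$ and $m_l>0$ is a lower bound for $R$ over the time projection of $\supp\gamma_l$. Only finitely many steps affect a given compact time interval. We obtain a subsolution with the same quadratic averages and
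\[
0<R'\le\tfrac12R,\qquad|V'-V|\le C\sqrt{\tr R},\qquad\sup_t\|V'-V\|_{H^{-1}}\le\eta .
\]
Repeat this with $\eta/2,\eta/4,\dots$ in place of $\eta$. The fields converge locally uniformly to a solution $U$ with the stated properties, and $\sup_t\|U-V\|_{H^{-1}}\le2\eta$. We have $U\ne V$, since $\int|U|^2>\int|V|^2$. Letting $\eta\to0$ therefore gives infinitely many different solutions.
\end{proof}

\section{Iterative construction}\label{sec:proof}

Start from Lemma~\ref{lem:first} with a small parameter $\eps_0$, and apply Lemma~\ref{lem:next} repeatedly. Stage $n$ has a flow $(X_n,r_n)$ on $[0,S_n]$, a time $t_n$ and a parameter $\eps_n$. The objects in \eqref{param}, \eqref{A} and \eqref{heat} receive the index $n$, and we write $B_n=B_{\eps_n}$.

It is important that Proposition~\ref{prop:layer} defines $X_{n+1}$, and its Eulerian field $U_{n+1}$, on all of $[0,S_n]$. We have
\begin{equation}\label{order}
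t_n<t_{n+1}<S_{n+2}<t_n+\eps_n<S_{n+1}=t_n+2\eps_n,\qquad L_n^3\le L_{n+1}\le2L_n^3,
\end{equation}
and
\begin{equation}\label{close}
|U_{n+1}-U_n|\le\lambda_n^{-1/2}\qquad\text{on }[0,S_n]\times\T^2 .
\end{equation}
Thus $t_n$ increases and $S_n$ decreases to a common limit $T$. The fields $U_n$ are uniformly bounded, and all the sources $r_n$ vanish on $[0,T]$.

\subsection{Proof of Theorem \ref{thm:main}}

\noindent\textbf{Step 1: Smoothness before $T$ and blow-up.}
By \eqref{close}, $U_n$ converges uniformly on $[0,T]\times\T^2$ to a continuous weak solution $U$ of \eqref{B}. Let $U_{\rm in}=U(0)$.

On $[0,t_{n-1}]$, Lemma~\ref{lem:next} gives $A_ny_n\le\eps_n^{-5}\exp(-e^{L_{n-1}/20})$. By \eqref{order}, this is smaller than any fixed power of $1/\lambda_n$ for large $n$. The same is true of $\delta_n\le\lambda_n^Cb_n$. On the other hand $P_n=\lambda_n^{o(1)}$. Hence Proposition~\ref{prop:layer}(c) shows that, for each $k$ and all large $n$,
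\begin{equation}\label{Ck}
\|X_{n+1}-X_n\|_{C^k}+\|\dot X_{n+1}-\dot X_n\|_{C^k}\le\lambda_n^{-1/2}\qquad\text{on }[0,t_{n-1}].
\end{equation}
The maps $X_n$ preserve area, so their inverses also converge in every $C^k$, locally uniformly on $[0,T)$. Thus $U$ is smooth in space on $[0,T)$, and the equation makes it smooth in time. In particular $U_{\rm in}\in C^\infty$.

Let $X=\lim X_n$ and $F=\nabla X$. From $\rho\circ X=-a_2$ and $X(t,0)=0$ we get $\de_{x_2}\rho(t,0)=-F_{11}(t,0)$. By \eqref{xi}, Proposition~\ref{prop:layer}(b), and \eqref{Ck} for the indices larger than $n$,
\[
\de_{x_2}\rho(t_n,0)\ge\eps_n^{-3}\qquad\text{for all large }n .
\]
This proves (i). By continuity, both losses in \eqref{defects} vanish on $[0,T]$.

\medskip
\noindent\textbf{Step 2: Uniqueness up to $T$.}
Let $U'$ be admissible with the same datum. Test its equation against $U$. Since $\|U'(t)\|_{L^2}\le\|U_{\rm in}\|_{L^2}$ and $\mathcal J$ is skew-symmetric, we get
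\[
\|U'(t)-U(t)\|_{L^2}^2\le2\int_0^t\|\nabla U\|_{L^\infty}\|U'-U\|_{L^2}^2\qquad(t<T).
\]
Gr\"onwall's inequality and weak continuity prove (ii).

\medskip
\noindent\textbf{Step 3: The mean flow after $T$.}
The intervals $I_n=[S_{n+2},S_{n+1}]$, $n\ge0$, cover $(T,S_1]$. Both $U_{n+1}$ and $U_{n+2}$ are defined on $I_n$. Write $t=t_n+\eps_ns$ there.

On $I_n$, the only nonzero $\dot r'_k$ is $\dot r_n'=\dot B_n\dv_a(\varphi_n\xi_n)$, and it is supported in $1\le s\le\frac32$. By Piola's identity, the density source of $U_{n+2}$ is $-\dv j$, where
\[
j\circ X_{n+2}=-\dot B_n\,\varphi_n\,F_{n+2}\,\xi_n .
\]
On $\supp\varphi_n$ we have $1/P_{n+1}\le|a|\le\lambda_n^{-2}$. Two applications of Proposition~\ref{prop:layer}(b) give $|F_{n+2}-\hat F_n|\le2\eps_n^{10}$ there, so $F_{n+2}\xi_n=e_2+O(\eps_n^5)$. On the same set and for $t\in I_n$, we have $r_{n+2}=r_n'$ and $|\nabla r_n'|\le\lambda_n^Cb_n$. Also
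\[
(j\cdot\nabla\rho_{n+2})\circ X_{n+2}=-\dot B_n\,\varphi_n\,\xi_n\cdot(\nabla r_n'-e_2).
\]
With \eqref{xi}, we conclude that
\begin{equation}\label{flux}
\int|j|\le2\dot B_n,\qquad-\int j_2\ge\tfrac34\dot B_n,\qquad-\int j\cdot\nabla\rho_{n+2}\ge\tfrac32\eps_n^{-3}\dot B_n .
\end{equation}

Once this flux has acted, we remove the finer layer. Let $\kappa(t)=1-\vartheta(s-\frac12)$, which equals $1$ for $s\le\frac32$ and $0$ at $s=2$. On $I_n$ define
\begin{align*}
V&=\kappa U_{n+2}+(1-\kappa)U_{n+1},\\
M^0&=\kappa\,U_{n+2}\otimes U_{n+2}+(1-\kappa)\,U_{n+1}\otimes U_{n+1}-\dot\kappa\,\mathcal D(U_{n+2}-U_{n+1})+j\otimes e_3+e_3\otimes j,
\end{align*}
where $j=(j_1,j_2,0)$. The operator $\mathcal D$ can be applied because the fields are odd. These definitions match at the endpoints of the intervals, and
\[
\de_tV+\dv M^0+\nabla q=\mathcal JV\qquad\text{on }(T,S_1)\times\T^2 .
\]
For $\frac32\le s\le2$ we have $j=0$, and \eqref{close} gives
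\begin{equation}\label{switch}
|M^0-U_{n+1}\otimes U_{n+1}|+|M^0-V\otimes V|\le C\eps_n^{-1}\lambda_{n+1}^{-1/2}\le b_n^2 .
\end{equation}
Since $|j|\le\lambda_n^Cb_n$, we have $V\to U(T)$ and $M^0\to U(T)\otimes U(T)$ uniformly as $t\downarrow T$.

\medskip
\noindent\textbf{Step 4: The two deficits.}
For a symmetric matrix field $M$ on $(T,S_1]\times\T^2$, set
\begin{align*}
D_1[M](t)&=\tfrac12\|u(T)\|_{L^2}^2-\tfrac12\int(M_{11}+M_{22})-\int_T^t\!\!\int M_{23},\\
D_2[M](t)&=\tfrac12\|\varrho(T)\|_{L^2}^2-\tfrac12\int M_{33}+\int_T^t\!\!\int M_{23}.
\end{align*}
Let $B=\sum_nB_n$. This function is continuous and nondecreasing, and it vanishes exactly on $[0,T]$. On $I_n$ it equals $B_n+\sum_{k>n}b_k$.

Both $D_i[M^0]$ tend to zero as $t\downarrow T$. On the part of $I_n$ where $s\le\frac32$, the energy identities for $U_{n+2}$ give
\[
\de_tD_1[M^0]=-\int j_2,\qquad\de_tD_2[M^0]=-\int j\cdot\nabla\rho_{n+2}.
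\]
On the rest of $I_n$, the field $U_{n+1}$ has no source, so by \eqref{switch} both deficits change by $O(b_n^2)$. At those times $B_n$ has already reached the value $b_n$. Summing over the intervals and using \eqref{flux}, we obtain
\begin{equation}\label{deficit}
D_1[M^0]\ge\tfrac12B,\qquad D_2[M^0]\ge\sum_{k\ge n}\eps_k^{-3}B_k\ge\eps_n^{-3}B\qquad\text{on }I_n .
\end{equation}
By \eqref{order}, $e^{-N_n}\le b_{n+1}$. So \eqref{rate} and \eqref{flux} give
\begin{equation}\label{cost}
\int|j|\le C\eps_n^{-5/4}B\qquad\text{on }I_n .
\end{equation}
This is where the deficit produced in layer $n+1$ starts the flux in layer $n$.

\medskip
\noindent\textbf{Step 5: The continuations.}
Fix $T'\in(T,S_1)$ and set $D=B/4$. Let $d_1,d_2$ be as in (iii), and extend them by constants to $[T',S_1]$. On $I_n$ put
\[
M=M^0+\operatorname{diag}\Big(\eps_n^{3/2}|j|+c_1(t),\ \ \eps_n^{3/2}|j|+c_1(t),\ \ \eps_n^{-3/2}|j|+c_2(t)\Big).
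\]
The divergence of the added matrix is a gradient. We define the continuous functions $c_1,c_2$ by requiring that $D_i[M]=d_i$, that is,
\[
4\pi^2c_1=D_1[M^0]-d_1-\eps_n^{3/2}\!\int|j|,\qquad
2\pi^2c_2=D_2[M^0]-d_2-\tfrac12\eps_n^{-3/2}\!\int|j| .
\]
By \eqref{cost}, the last terms are at most $C\eps_n^{1/4}B$ and $C\eps_n^{1/4}\eps_n^{-3}B$ respectively. Thus \eqref{deficit} gives $c_1,c_2\ge cB>0$. Also $c_1,c_2\to0$ as $t\downarrow T$.

Let $R=M-V\otimes V$. Where $s\le\frac32$,
\[
R=\begin{pmatrix}\eps_n^{3/2}|j|\operatorname{Id}_2&j\\ j^T&\eps_n^{-3/2}|j|\end{pmatrix}+\operatorname{diag}(c_1,c_1,c_2)>0 .
\]
Where $s\ge\frac32$, \eqref{switch} gives $R\ge(cb_n-b_n^2)\operatorname{Id}>0$. Hence $(V,R)$ is a subsolution on $(T,S_1)\times\T^2$ with $R>0$, and $R\to0$ uniformly as $t\downarrow T$.

Lemma~\ref{lem:ci} gives infinitely many continuous solutions $U'$ of \eqref{B} on $(T,S_1)$ with $\int U'\otimes U'=\int M$ at every time. By the last paragraph of its proof, infinitely many of them already differ on $(T,T']$. Since $|U'-V|\le C\sqrt{\tr R}$, each tends uniformly to $U(T)$ as $t\downarrow T$. Joining $U'$ to $U$ at time $T$ gives a weak solution in $C([0,T']\times\T^2)$ with datum $U_{\rm in}$. Its losses in \eqref{defects} vanish on $[0,T]$, and afterwards they equal $D_i[U'\otimes U']=D_i[M]=d_i$. This proves (iii). \qed

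\end{document}
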